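# Almost every measure-preserving homeomorphism is a Bernoulli shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oxtoby and Ulam proved that ergodicity is generic, in the sense of Baire category, among the measure-preserving homeomorphisms of a manifold. Halmos proved the same for the automorphisms of a Lebesgue space. We settle the corresponding problem for Christensen's measure-theoretic notion of "almost every", which goes back to Mycielski (1992). In both groups almost every element is ergodic, and is in fact isomorphic to the Bernoulli shift of infinite entropy. In particular, the automorphism group of a Lebesgue space has a conjugacy class whose complement is Haar null. Moreover, almost every finite tuple generates a free group all of whose nontrivial elements are Bernoulli shifts.

## 1. Introduction

A subset of a Polish group $G$ is *Haar null* if it lies in a Borel set $B$ for which there is a Borel probability measure $\xi$ with $\xi(gBh)=0$ for all $g,h\in G$ [Ch, My, HSY, EN]. A property is *prevalent*, or holds for *almost every* element, if it fails only on a Haar null set.

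We consider two kinds of groups.

* $\operatorname{Aut}(Y,\mu)$ is the group of invertible measure-preserving transformations of a standard nonatomic probability space, with the weak topology.
* $\operatorname{Homeo}(M,\mu)$ is the group of $\mu$-preserving homeomorphisms of $M$, with the uniform topology. Here $M$ is a compact connected manifold of dimension at least 2, possibly with boundary, and $\mu$ is a nonatomic Borel probability measure of full support with $\mu(\partial M)=0$.

### Previous results

The Baire category picture is classical. A generic element of $\operatorname{Aut}(Y,\mu)$ is weakly mixing [Ha] but not mixing [Ro], and every conjugacy class is meager (see [dJ]). A generic element of $\operatorname{Homeo}(M,\mu)$ is ergodic [OU], and again it is weakly mixing but not mixing [KS]. See [AP, Gu] for accounts of this theory.

The problem of the prevalence of ergodicity was raised by Mycielski [My]. The behaviour of almost every element has since been studied in several other groups. Dougherty and Mycielski [DM] treated the infinite symmetric group. Darji, Elekes, Kalina, Kiss and Vidnyánszky treated automorphism groups of countable structures [D1] and the homeomorphism groups of the interval and the circle [D2]. To our knowledge, even the prevalence of ergodicity has remained open for both groups above.

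### New results

Let $\mathbf B_\infty$ denote the shift on $[0,1]^{\mathbb Z}$ with product Lebesgue measure.

**Theorem 1.** *Let $G=\operatorname{Aut}(Y,\mu)$ or $G=\operatorname{Homeo}(M,\mu)$.*

1. *Almost every element of $G$ is measure-theoretically isomorphic to $\mathbf B_\infty$.*
2. *For each $r\ge1$, almost every $(f_1,\dots,f_r)\in G^r$ freely generates a free group in which every nontrivial element is isomorphic to $\mathbf B_\infty$.*

Thus ergodicity is prevalent. So is mixing, although the mixing elements form a meager set. One conjugacy class of $\operatorname{Aut}(Y,\mu)$ has Haar null complement. Almost every element of $\operatorname{Homeo}(M,\mu)$ is topologically mixing and has infinite topological entropy.

Theorem 1 follows from a single construction on the cube. Fix $d\ge2$, and let $X=[0,1]^d$ carry Lebesgue measure $\lambda$. Put $\mathcal A=\operatorname{Aut}(X,\lambda)$. Let $H$ be the Polish group of $\lambda$-preserving homeomorphisms of $X$ that fix $\partial X$ pointwise. The inclusion $H\to\mathcal A$ is continuous.

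By a *word* of length $L\geq1$ in $r$ letters we mean a cyclically reduced one. This is a sequence $W=((j_p,\sigma_p))_{p=1}^L$ in $\{1,\dots,r\}\times\{\pm1\}$ such that $(j_{p+1},\sigma_{p+1})\ne(j_p,-\sigma_p)$ for all $p$ modulo $L$. For $a=(a_0,\dots,a_L)\in\mathcal A^{L+1}$ and $x\in\mathcal A^r$, put
$$W_a(x)=a_L\,x_{j_L}^{\sigma_L}\,a_{L-1}\cdots a_1\,x_{j_1}^{\sigma_1}\,a_0 .$$
For Theorem 1(1), only the case $W_a(x)=a_1xa_0$ is needed.

**Theorem 2.** *There is a compactly supported Borel probability measure $\xi$ on $H$ with the following property. For every word $W$ of length $L$ in $r$ letters and every $a\in\mathcal A^{L+1}$, the transformation $W_a(x)$ is isomorphic to $\mathbf B_\infty$ for $\xi^r$-almost every $x$.*

### Method

The key idea comes from [D1, Section 4], which develops [DM]. There a random automorphism $p$ is built in stages. At stage $n$, values are drawn from $N_n$ possibilities, and $N_n$ is chosen after the number of dangerous values has been bounded. The probability that two partial orbits of $ph$ collide is then summable over the stages, uniformly in the translate $h$. The Borel–Cantelli lemma finishes the argument.

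We apply this idea to random permutations of very small cubes. Until a collision occurs, an orbit is indistinguishable from a Markov chain. Each stage therefore makes the transformation imitate a mixing Markov chain for as long as we wish, whatever the translate and the other stages are.

The additional point is to make stage $n$ imitate its chain until the chain of stage $n+1$ has had time to mix. The chains then converge in Ornstein's $\bar d$-metric. We reconcile this requirement with convergence in $H$ by multiplying the odd stages and the even stages separately.

## 2. Preliminaries

For $x\in H$ put $\|x\|=\sup_y|x(y)-y|$. For $S,T\in\mathcal A$ put
$$\Delta(S,T)=\lambda\{y:Sy\ne Ty\}.$$
This is a bi-invariant metric. It is Borel on $\mathcal A^2$, being the increasing limit of the continuous functions
$$\lambda\{y: Sy\text{ and }Ty\text{ lie in different dyadic cubes of generation }n\}.$$
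When only the measure matters, we take all cubes, including $X$, to be half-open.

A *process* is a shift-invariant probability measure $\nu$ on $A^{\mathbb Z}$, where $A$ is finite. We write $\nu|_t$ for its marginal on $t$ consecutive coordinates and $h(\nu)$ for its entropy. We call $\nu$ *Bernoulli* if the shift with measure $\nu$ is isomorphic to a Bernoulli shift.

For $T\in\mathcal A$ and a finite partition $P:X\to A$, let $[T,P]$ be the law of $(P(T^sy))_{s\in\mathbb Z}$, where $y$ has law $\lambda$. Write $\operatorname{TV}(p,q)=\sup_E|p(E)-q(E)|$. The $T$-orbit and the $T'$-orbit of a point agree until the former enters $\{T\ne T'\}$. Hence
$$\operatorname{TV}\big([T,P]|_t,[T',P]|_t\big)\le t\,\Delta(T,T').\tag{1}$$

For laws $p,q$ on $A^t$, let $\bar d_t(p,q)$ be the minimum, over all couplings, of the expected proportion of coordinates that differ. This is a metric, and $\bar d_t\le\operatorname{TV}$. For processes,
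$$\bar d(\nu,\nu')=\lim_t\bar d_t(\nu|_t,\nu'|_t)=\sup_t\bar d_t(\nu|_t,\nu'|_t),$$
where the second equality follows from the superadditivity of $t\bar d_t$.

We use four standard facts.

* **(F1)** [FO] Suppose that $\beta_s\to0$. Suppose also that, conditionally on any cylinder of positive measure in the coordinates $\le0$, the law of the coordinates $\ge s$ is within $\beta_s$ of its unconditional law in total variation. Then the process is weak Bernoulli, and hence Bernoulli.
* **(F2)** ([O2]; see also [Sh, Chapter IV].) A $\bar d$-limit of Bernoulli processes on a fixed finite alphabet is Bernoulli.
* **(F3)** [O1] Let $P_1,P_2,\dots$ be successively finer finite partitions that generate the $\sigma$-algebra. If every $[T,P_j]$ is Bernoulli and $T$ has infinite entropy, then $T$ is isomorphic to $\mathbf B_\infty$.
* **(F4)** (Fano's inequality.) $|h(\nu)-h(\nu')|\le\bar d(\nu,\nu')\log|A|+\log2$.

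## 3. Markov chains that mix uniformly

Fix $\ell\ge2$ and put $m=\ell^d$. Divide $X$ into cubes $A_1,\dots,A_m$ of side $1/\ell$, numbered so that consecutive cubes share a face. Consider the following involutions of $\{1,\dots,m\}$:
$$\tau_0=\mathrm{id},\qquad\tau_1=(1\,2)(3\,4)\cdots,\qquad\tau_2=(2\,3)(4\,5)\cdots .$$
Let $Q_\ell$ be the following Markov kernel on $X$. From a point of $A_i$, choose $e\in\{0,1,2\}$ uniformly and jump to a uniform point of $A_{\tau_e(i)}$. This kernel preserves $\lambda$, and each $Q_\ell(y,\cdot)$ has density at most $m$.

On densities, $Q_\ell$ acts by averaging over each $A_i$ and then applying the mean of the three permutation matrices. That mean is a symmetric irreducible stochastic matrix with spectrum in $[-1/3,1]$. Hence $Q_\ell$ has norm at most some $\rho=\rho(\ell)\in(0,1)$ on the mean-zero functions in $L^2(\lambda)$.

Given $a\in\mathcal A^{L+1}$ with $L\ge1$, let $(Y_s)_{s\in\mathbb Z}$ be the stationary Markov chain with marginal $\lambda$ whose single step applies, in order,
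$$a_0,\ Q_\ell,\ a_1,\ Q_\ell,\ \dots,\ Q_\ell,\ a_L .$$
In other words, every letter in $W_a(x)$ is replaced by an independent random jump. Let $[Q_\ell,a,P]$ be the law of $(P(Y_s))_{s\in\mathbb Z}$.

The cylinder probabilities of $[Q_\ell,a,P]$ and $[T,P]$ are continuous in $a$ and $T$. Indeed, they are matrix coefficients of finite products of Koopman operators and fixed bounded operators. This gives the measurability needed below.

**Lemma 3.** *Let $\nu=[Q_\ell,a,P]$.*

*(a) $\nu$ is Bernoulli.*

*(b) If $P$ has $k$ atoms of equal measure, then $h(\nu)\ge\log(k/m)$.*

*(c) For $0<\varepsilon<1$ there is an integer $t^*(\ell,\varepsilon)$, independent of $L$, $a$ and $P$, such that for all $t\ge t^*(\ell,\varepsilon)$ and $B\ge1$,*
$$\bar d_{Bt}\big(\nu|_{Bt},(\nu|_t)^{\otimes B}\big)\le\varepsilon .$$

Part (c) is a uniform version of Shields's almost block independence [Sh].

*Proof.* Let $f_s$ be the density of $Y_s$ given $Y_0=y$. Then $f_1\le m$, so $\|f_1-1\|_2\le\sqrt m$. The maps $a_p$ act isometrically on $L^2$ and fix constants. Therefore
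$$\|f_s-1\|_1\le\|f_s-1\|_2\le\beta_s:=\sqrt m\,\rho^{s-1}.$$
By the Markov property, the hypothesis of (F1) holds with these $\beta_s$. This proves (a).

In the situation of (b), every symbol has conditional probability at most $m/k$ given the past. This proves (b).

For (c), choose $s$ with $\beta_s\le\varepsilon/2$, and take $t^*\ge2s/\varepsilon$. Cut the process into blocks of length $t\geq t^*$, and condition on the earlier blocks. The next block, with its first $s$ symbols deleted, has a law within $\beta_s$ of its unconditional law. So the conditional law of the whole block can be coupled with $\nu|_t$ with expected proportion of disagreements at most $s/t+\beta_s\le\varepsilon$.

Use these couplings successively. The first sequence of blocks has law $\nu|_{Bt}$. Each block of the second sequence has conditional law $\nu|_t$ given all the earlier blocks of both sequences. So the second sequence has law $(\nu|_t)^{\otimes B}$. ∎

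Let $\nu=[Q_\ell,a,P]$ and $\nu'=[Q_{\ell'},a',P]$. We have $\bar d_{Bt}(p^{\otimes B},q^{\otimes B})\le\operatorname{TV}(p,q)$ for laws $p,q$ on $A^t$. Part (c) and the triangle inequality, with $B\to\infty$, therefore give
$$\bar d(\nu,\nu')\le\varepsilon+\varepsilon'+\operatorname{TV}(\nu|_t,\nu'|_t)\qquad\text{if }t\ge\max\{t^*(\ell,\varepsilon),t^*(\ell',\varepsilon')\}.\tag{2}$$

## 4. One random stage

Put $V_\ell=\{x\in H:\|x\|\le6\sqrt d/\ell\}$. These sets form a base of neighbourhoods of the identity in $H$.

**Proposition 4.** *Fix $\ell\ge2$, integers $t,L_0\ge1$, a finite partition $P$, and $\varepsilon>0$. There is a compactly supported Borel probability measure $\zeta$ on $V_\ell$ such that*
$$\int\operatorname{TV}\big([W_a(x),P]|_t,\ [Q_\ell,a,P]|_t\big)\,d\zeta^r(x)\le\varepsilon$$
*for every word $W$ of length $L\le L_0$, in any number $r$ of letters, and every $a\in\mathcal A^{L+1}$.*

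We first construct a discontinuous random transformation satisfying this estimate, and then approximate it by homeomorphisms.

### 4.1. A random permutation of small cubes

Let $N$ be a large $d$-th power. Divide every $A_i$ into $N$ congruent small cubes. Give a point of $X$ the coordinates $(i,\kappa,u)$, where

* $A_i$ is the cube containing it;
* its *address* $\kappa\in\{1,\dots,N\}$ is the position of its small cube within $A_i$;
* $u\in[0,1)^d=\mathbb T^d$ is its rescaled position within the small cube.

In these coordinates $\lambda$ is the product of the three uniform measures.

Choose independently a uniform permutation $\pi$ of $\{1,\dots,N\}$ and, for each $\kappa$, uniform elements $e(\kappa)\in\{0,1,2\}$ and $\theta(\kappa)\in\mathbb T^d$. Define $S\in\mathcal A$ by
$$S(i,\kappa,u)=\big(\tau_{e(\kappa)}(i),\ \pi(\kappa),\ u+\theta(\kappa)\big).\tag{3}$$

**Lemma 5.** *Let $\mathbf S=(S_1,\dots,S_r)$ consist of independent copies of $S$. If $P$ has $k$ atoms, then for every word $W$ of length $L$ and every $a\in\mathcal A^{L+1}$,*
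$$\mathbb E\operatorname{TV}\big([W_a(\mathbf S),P]|_t,\ [Q_\ell,a,P]|_t\big)\le k^t\sqrt{3\gamma},\qquad\text{where }\gamma=\frac{8L^2t^2m}{N}.$$

*Proof.* Fix Borel representatives of the $a_p$, and put $T=W_a(\mathbf S)$. Let $y,y'$ be independent uniform points, independent of $\mathbf S$.

*Claim.* The joint law of $(T^sy)_{0\le s<t}$ and $(T^sy')_{0\le s<t}$ is within $\gamma$, in total variation, of the law of two independent copies of $(Y_s)_{0\le s<t}$.

Regard the data defining $S_j$ as a uniform perfect matching between the vertices $(j,+1,\kappa)$ and the vertices $(j,-1,\kappa')$, with an independent label $(e,\theta)$ on each edge. To evaluate $S_j^\sigma$ at $(i,\kappa,u)$, we look up the edge at the *input vertex* $(j,\sigma,\kappa)$. If its other end, the *output vertex*, is $(j,-\sigma,\kappa')$, the answer is
$$(\tau_e(i),\ \kappa',\ u+\sigma\theta).\tag{4}$$

Compute the first orbit and then the second, revealing edges only when they are needed. This takes at most $2Lt$ queries. Suppose that an input vertex lies on no revealed edge. Conditionally on the history, its partner is then uniform among the unused vertices on the opposite side, and its label is uniform and independent.

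Compare this with an *ideal* computation, in which each query is answered by (4) with a fresh uniform triple $(\kappa',e,\theta)$. The ideal answer to a query at $z$ has law $Q_\ell(z,\cdot)$. So the ideal computation produces two independent copies of the Markov chain.

A uniform vertex conditioned to be unused is uniform among the unused vertices. Hence the two computations can be coupled so that they agree whenever all the input and output vertices of the ideal computation are distinct.

We bound the probability of a coincidence in the ideal computation. The two vertices of a single query are on opposite sides, so they differ. For the $p$-th query, made at a point $Z_p$, there are three other possibilities.

1. Its output vertex equals a given vertex of an earlier query. This has probability at most $1/N$.
2. Its input vertex equals a given earlier input vertex, or the output vertex of a given query with index at most $p-2$. Condition on $Z_1,\dots,Z_{p-1}$ and the first $p-2$ triples. These data determine the earlier vertex. The point $Z_p$ is either the uniform point $a_0y'$, or the image of the previous answer under a fixed element of $\mathcal A$. So its conditional density is at most $m$. The points with a given address have measure $1/N$, so the probability is at most $m/N$.
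3. Its input vertex equals the output vertex of query $p-1$. Within one orbit this is impossible, because $W$ is cyclically reduced. At the start of the second orbit it has probability at most $1/N$.

There are at most $2L^2t^2$ pairs of queries, and each gives four pairs of vertices. The total probability is at most $\gamma$, which proves the claim.

We finish with a standard second moment argument. For a block $w$ of length $t$, let $p_{\mathbf S}(w)$ and $p(w)$ be its probabilities under $[T,P]$ and $[Q_\ell,a,P]$. Then $\mathbb E\,p_{\mathbf S}(w)$ is the probability that the first orbit has $P$-name $w$. Likewise, $\mathbb E\,[p_{\mathbf S}(w)^2]$ is the probability that both orbits do. By the claim,
$$|\mathbb E\,p_{\mathbf S}(w)-p(w)|\le\gamma,\qquad|\mathbb E\,[p_{\mathbf S}(w)^2]-p(w)^2|\le\gamma .$$
Hence $\mathbb E\,[(p_{\mathbf S}(w)-p(w))^2]\le3\gamma$. Apply the Cauchy–Schwarz inequality and sum over the $k^t$ blocks. ∎

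### 4.2. Passing to homeomorphisms

The next lemma is of the type of the Lusin theorems of Oxtoby, White, and Alpern and Edwards (see [AE]). We give a direct proof. This is where $d\ge2$ is used.

**Lemma 6.** *Every transformation of the form (3) is a $\Delta$-limit of elements of $V_\ell$.*

*Proof.* For an axis-parallel box $R\subset X$, consider the elements of $H$ that are the identity outside the interior of $R$. Let $\Gamma_R$ be their $\Delta$-closure in $\mathcal A$. This is a group, because $\Delta$ is bi-invariant. Also $\Gamma_{R'}\subset\Gamma_R$ whenever $R'\subset R$.

*Flips.* Rescale $R$ to $[-1,1]^d$, and write its points as $(y_1,y_2,z)$. We show that the flip $(y_1,y_2,z)\mapsto(-y_1,-y_2,z)$, extended by the identity outside $R$, belongs to $\Gamma_R$.

Put $v=\max(|y_1|,|y_2|)$. Let $\varphi\in\mathbb R/\mathbb Z$ be normalized arclength along the boundary of $[-v,v]^2$, measured from $(v,0)$. The volume element is $8v\,dv\,d\varphi\,dz$, and the flip is $\varphi\mapsto\varphi+\frac12$. Take a continuous function $\chi(v,z)$ that vanishes on $\partial R$ and equals 1 outside a set of small volume. Then
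$$(v,\varphi,z)\mapsto\big(v,\ \varphi+\tfrac12\chi(v,z),\ z\big)$$
is a volume-preserving homeomorphism of $R$ that fixes $\partial R$. It agrees with the flip outside that small set.

*Rotations.* Cut $R$ along a hyperplane $y_1=c$. Flip each of the two pieces, and then flip $R$. The result is $y_1\mapsto y_1+1-c \pmod 2$, with the other coordinates unchanged. The same works in every coordinate. So $\Gamma_R$ contains every translation of $R$ viewed as a torus.

*Permutations.* Exchanging two adjacent congruent cubes by translation is a torus translation of their union. Transpositions along the edges of a finite connected graph generate its symmetric group. So if $R$ is a union of small cubes, $\Gamma_R$ contains every permutation of those cubes by translations.

Now write $S=U_0U_1U_2$, where
$$U_0(i,\kappa,u)=(i,\pi(\kappa),u+\theta(\kappa)).$$
For $e=1,2$, the map $U_e$ sends $(i,\kappa,u)$ to $(\tau_e(i),\kappa,u)$ if $e(\kappa)=e$, and fixes it otherwise.

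By the above, each of the three factors is a product of elements of groups $\Gamma_R$, where the boxes $R$ have disjoint interiors and have the form $A_i$ or $A_i\cup A_{i+1}$. These boxes have diameter at most $2\sqrt d/\ell$. So each factor is a $\Delta$-limit of elements $x\in H$ with $\|x\|\le2\sqrt d/\ell$. Multiplying the three approximations proves the lemma. ∎

*Proof of Proposition 4.* Choose $N$ so large that the bound in Lemma 5 is at most $\varepsilon/2$ for all $L\le L_0$. Put $\eta=\varepsilon/(4tL_0)$.

The transformation $S=S_\omega$ depends continuously on the parameter $\omega=(\pi,e,\theta)$. So the set
$$\{(\omega,x):x\in V_\ell,\ \Delta(x,S_\omega)<\eta\}$$
is Borel. By Lemma 6, its section over each $\omega$ is nonempty. The Jankov–von Neumann theorem [Ke, 18.1] gives a universally measurable selection $\omega\mapsto x_\omega$.

By tightness, $x_\omega$ lies in some compact subset of $V_\ell$ with probability at least $1-\eta$. Replace $x_\omega$ by the identity when it does not. The law $\zeta$ of $x_\omega$ now has compact support in $V_\ell$, and $\mathbb E\,\Delta(x_\omega,S_\omega)\le2\eta$.

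Take $r$ independent copies of the pair $(x_\omega,S_\omega)$. By bi-invariance,
$$\mathbb E\,\Delta\big(W_a(x),W_a(\mathbf S)\big)\le2L\eta .$$
By (1) and Lemma 5, the integral in the proposition is at most $2tL\eta+\varepsilon/2\le\varepsilon$. ∎

## 5. Proof of Theorem 2

### 5.1. The measure

Fix a complete compatible metric $D$ on $H$. We choose integers $\ell_n$, partitions $P_n$, and measures $\zeta_n$ with compact supports $C_n\subset V_{\ell_n}$.

Set $t_0=0$. As soon as $\ell_1,\dots,\ell_n$ are known, put
$$m_n=\ell_n^d,\qquad t_n=\max\{n,\ t_{n-1},\ t^*(\ell_n,2^{-n})\}.$$
Start with $\ell_1=\ell_2=2$. At step $n\ge1$, the numbers $\ell_1,\dots,\ell_{n+1}$ are known, and hence so is $t_{n+1}$. Do the following.

1. Let $P_n$ be a partition of $X$ into $k_n$ congruent dyadic cubes that refines the earlier partitions and has $k_n\ge\max\{m_n^2,2^n\}$.
2. Let $\zeta_n$ be given by Proposition 4 with
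$$\ell=\ell_n,\qquad t=t_{n+1},\qquad L_0=n,\qquad P=P_n,\qquad\varepsilon=2^{-n}.$$
3. Let $K_n=C_1C_3\cdots C_n$ if $n$ is odd, and $K_n=C_2C_4\cdots C_n$ if $n$ is even. Since $K_n$ is compact, we can choose $\ell_{n+2}\ge 2$ so large that $D(cu,c)\le2^{-n}$ for all $c\in K_n$ and $u\in V_{\ell_{n+2}}$.

By item 3, both infinite products in
$$\Pi(z_1,z_2,\dots)=(z_1z_3z_5\cdots)(z_2z_4z_6\cdots)$$
converge in $H$, uniformly on the compact space $\prod_nC_n$. So $\Pi$ is continuous. Let $\xi$ be the image of $\bigotimes_n\zeta_n$ under $\Pi$. It has compact support.

### 5.2. Each stage imitates its Markov chain

Fix a word $W$ of length $L$ in $r$ letters, and fix $a\in\mathcal A^{L+1}$. Let $z_{j,n}$, for $1\le j\le r$ and $n\ge1$, be independent, with $z_{j,n}$ of law $\zeta_n$. Put
$$x_j=\Pi(z_{j,1},z_{j,2},\dots),\qquad T=W_a(x_1,\dots,x_r),\qquad\mathbf z_n=(z_{1,n},\dots,z_{r,n}).$$

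For each $n$ we can write $x_j=b_{j,n}\,z_{j,n}\,c_{j,n}$, where $b_{j,n}$ and $c_{j,n}$ are Borel functions of the $z_{j,i}$ with $i\ne n$. Substituting into $W_a$ gives
$$T=W_{a^{(n)}}(\mathbf z_n),$$
where the random tuple $a^{(n)}\in\mathcal A^{L+1}$ is independent of $\mathbf z_n$.

Define the random processes
$$\nu^j=[T,P_j],\qquad\nu^j_n=[Q_{\ell_n},a^{(n)},P_j],$$
and the random errors
$$\delta_n=\operatorname{TV}\big(\nu^n|_{t_{n+1}},\ \nu^n_n|_{t_{n+1}}\big).$$
Proposition 4 holds for every tuple of coefficients. Conditioning on $a^{(n)}$ therefore gives $\mathbb E\,\delta_n\le2^{-n}$ for $n\ge L$. Hence, almost surely,
$$\sum_n\delta_n<\infty .$$
Fix an outcome for which this holds. We show that $T$ is isomorphic to $\mathbf B_\infty$.

### 5.3. Convergence in $\bar d$

Let $j\le n$. Since $P_n$ refines $P_j$,
$$\operatorname{TV}\big(\nu^j|_t,\ \nu^j_n|_t\big)\le\delta_n\qquad\text{for all }t\le t_{n+1}.\tag{5}$$
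Apply (5) to $n$ and to $n+1$, both with $t=t_{n+1}$. This gives
$$\operatorname{TV}\big(\nu^j_n|_{t_{n+1}},\ \nu^j_{n+1}|_{t_{n+1}}\big)\le\delta_n+\delta_{n+1}.$$
The length $t_{n+1}$ is at least $t^*(\ell_n,2^{-n})$ and at least $t^*(\ell_{n+1},2^{-n-1})$. So (2) yields
$$\bar d(\nu^j_n,\nu^j_{n+1})\le2^{-n}+2^{-n-1}+\delta_n+\delta_{n+1}.$$
Put $\eta_n=2\sum_{i\ge n}(2^{-i}+\delta_i)$. Then $\eta_n\to0$, and $\bar d(\nu^j_n,\nu^j_{n'})\le\eta_n$ for all $n'>n$.

Now fix $t$, and take $n'>n$ with $t_{n'+1}\ge t$. Using $\bar d_t\le\bar d$ and (5), we get
$$\bar d_t\big(\nu^j_n|_t,\ \nu^j|_t\big)\le\eta_n+\delta_{n'} .$$
Let $n'\to\infty$, and then take the supremum over $t$. We obtain
$$\bar d(\nu^j_n,\nu^j)\le\eta_n\qquad\text{for all }j\le n.\tag{6}$$

Each $\nu^j_n$ is Bernoulli by Lemma 3(a). By (6) and (F2), the process $\nu^j=[T,P_j]$ is Bernoulli for every $j$.

Finally, combine Lemma 3(b), (F4), and (6) with $j=n$. Since $k_n\ge m_n^2$,
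$$h(T)\ge h(\nu^n)\ge\log\frac{k_n}{m_n}-\eta_n\log k_n-\log2\ge\Big(\frac12-\eta_n\Big)\log k_n-\log2 .$$
The right side tends to infinity, so $h(T)=\infty$. The partitions $P_j$ increase and generate the $\sigma$-algebra. By (F3), $T$ is isomorphic to $\mathbf B_\infty$. ∎

## 6. Proof of Theorem 1

We first transfer $\xi$ to $G$. If $G=\operatorname{Aut}(Y,\mu)$, identify $(Y,\mu)$ with $(X,\lambda)$ for $d=2$, and write $\hat x=x$ for $x\in H$.

If $G=\operatorname{Homeo}(M,\mu)$, take $d=\dim M$. We use the theorem of Brown and Oxtoby–Ulam, in the form of [AP, Theorem 9.6]. It provides a continuous surjection $\Phi:X\to M$ such that

* $\Phi$ maps the interior of $X$ homeomorphically onto its image;
* that image is disjoint from $\Phi(\partial X)$;
* $\Phi_*\lambda=\mu$.

Each $x\in H$ fixes $\partial X$ pointwise, and $\Phi$ is a quotient map. So the equation $\hat x\circ\Phi=\Phi\circ x$ defines an element $\hat x\in G$. The homomorphism $x\mapsto\hat x$ is continuous, because $\Phi$ is uniformly continuous. The map $\Phi$ is also an isomorphism of measure spaces.

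In both cases we therefore have a continuous homomorphism $\iota:G\to\mathcal A$ such that $\iota(f)$ is isomorphic to $f$ for every $f\in G$, and $\iota(\hat x)=x$ for every $x\in H$. Let $\hat\xi$ be the image of $\xi$ in $G$.

The elements of $\mathcal A$ isomorphic to $\mathbf B_\infty$ form one conjugacy class $\mathcal B$. Orbits of continuous actions of Polish groups on Polish spaces are Borel [Ke, 15.14], so $\mathcal B$ is Borel. Hence so is
$$E=\{f\in G^r:\iota(w(f))\in\mathcal B\text{ for every nontrivial }w\text{ in the free group }F_r\}.$$

Fix $g,h\in G^r$ and a nontrivial $w\in F_r$. The element $w$ is conjugate to a cyclically reduced word $W$. Therefore
$$\iota\big(w(g_1^{-1}\hat x_1h_1^{-1},\dots,g_r^{-1}\hat x_rh_r^{-1})\big)$$
is conjugate to $W_a(x)$, where $a$ depends only on $g$, $h$ and $W$. By Theorem 2, it lies in $\mathcal B$ for $\xi^r$-almost every $x$. Since $F_r$ is countable,
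$$\hat\xi^{\,r}\big(g\,(G^r\setminus E)\,h\big)=0 .$$
So $G^r\setminus E$ is Haar null.

The identity is not in $\mathcal B$, so every tuple in $E$ freely generates a free group. This proves (2), and the case $r=1$ gives (1). ∎
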